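\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumerate}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{openproblem}[proposition]{Open problem}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\title[Convex bodies and the potential near infinity]{A convex body need not be determined by its Newtonian potential near infinity}
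\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension \(n \ge 2\), we prove that there exist uniformly convex homogeneous bodies whose Newtonian potential coincides near infinity with that of another body diffeomorphic to a ball.
More generally, every smooth body is a \(C^{k}\) limit of analytic bodies, each of which shares all its harmonic moments with any prescribed number of other analytic bodies.
Hence, in the uniqueness theorem of Gardiner and Sj\"odin, equality of the potentials outside the union of the two bodies cannot be replaced by equality outside a large ball.
\end{abstract}

\maketitle

\section{Introduction}

Given \(n \ge 2\) and a bounded measurable function \(f\) with compact support in \(\R^{n}\), we consider its Newtonian potential
\[
U^{f}(x) \vcentcolon= \int_{\R^{n}} \Gamma(x - y) f(y) \dif y,
\]
where \(\Gamma\) is the usual fundamental solution of \(-\Delta\), logarithmic when \(n = 2\).
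If \(f = \one_{\Omega}\) is the characteristic function of a set \(\Omega\), we write \(U^{\Omega}\).
We use the notation
\[
f \sim g
\]
to mean that \(U^{f} = U^{g}\) outside some ball.
By the expansion of \(\Gamma\) in spherical harmonics, this amounts to
\[
\int_{\R^{n}} f h = \int_{\R^{n}} g h
\quad \text{for every harmonic polynomial \(h\).}
\]

The inverse problem of potential theory asks whether a homogeneous body can be recovered from its gravitational field.
Since a ball has the same field near infinity as a concentric shell of equal volume, one restricts attention to \emph{solids}, that is, bounded domains \(\Omega\) such that \(\R^{n} \setminus \overline{\Omega}\) is connected and \(\partial\Omega = \partial\overline{\Omega}\).
There are two natural hypotheses on a pair of solids \(\Omega\) and \(\Omega'\).
The first one,
\begin{equation}
\label{eqFar}
\one_{\Omega} \sim \one_{\Omega'},
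\end{equation}
says that no measurement made at a distance tells them apart.
The second one,
\begin{equation}
\label{eqUnion}
U^{\Omega} = U^{\Omega'} \quad \text{in \(\R^{n} \setminus (\Omega \cup \Omega')\),}
\end{equation}
is stronger, as it also concerns the cavities that the two solids may enclose together.

Novikov~\cite{Novikov} proved in 1938 that \eqref{eqFar} implies \(\Omega = \Omega'\) when \emph{both} solids are convex, or star-shaped with respect to a common point.
Without geometric assumptions the implication fails: Sakai~\cite{Sakai} found two distinct Jordan domains that satisfy \eqref{eqFar}.
We refer to \cite{Isakov, Zalcman} for further results and examples.

Between these two facts lies the classical question of whether convexity of \emph{one} of the solids is enough.
It is so when that solid is a ball~\cite{ASZ, Kuran}.
Under \eqref{eqUnion}, Shahgholian~\cite{Shahgholian} obtained uniqueness when \(\Omega \cap \Omega'\) is convex, and Gardiner and Sj\"odin~\cite{GS} when \(\Omega\) is convex.
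To our knowledge, the question has remained unanswered under \eqref{eqFar}.
We show that the answer is then negative, in every dimension and for analytic boundaries.

Before stating the result, we fix some terminology.
A \emph{smooth body} is a bounded domain whose boundary is a connected \(C^{\infty}\) hypersurface; such a domain is a solid.
It is an \emph{analytic body} if this hypersurface is real analytic.
Diffeomorphisms are \(C^{\infty}\) diffeomorphisms of \(\R^{n}\) unless stated otherwise.
We say that a diffeomorphism is \emph{supported} in an open set \(W\) if it is the identity outside a compact subset of \(W\).

\begin{theorem}
\label{theoremMain}
Let \(D \subset \R^{n}\) be a smooth body, let \(k, N \ge 1\) be integers and let \(\epsilon > 0\).
There exist diffeomorphisms \(\Phi_{0}, \dots, \Phi_{N}\), supported in the \(\epsilon\)-neighborhood of \(\partial D\), such that
\begin{enumerate}[(a)]
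\item the sets \(\Omega_{i} \vcentcolon= \Phi_{i}(D)\) are pairwise distinct analytic bodies,
\item \(\norm{\Phi_{0} - \id}_{C^{k}} < \epsilon\),
\item \(U^{\Omega_{0}}(x) = \dots = U^{\Omega_{N}}(x)\) whenever \(\dist(x, D) \ge \epsilon\).
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{theoremMain} in Section~\ref{sectionProof}.
Positivity of the principal curvatures is stable under \(C^{2}\) perturbations.
Taking for \(D\) a ball, we thus get

\begin{corollary}
\label{corollaryConvex}
For every \(n \ge 2\) and \(N \ge 1\), there exist a uniformly convex analytic body \(\Omega_{0} \subset \R^{n}\) and \(N\) other analytic bodies \(\Omega_{1}, \dots, \Omega_{N}\), whose closures are diffeomorphic to a closed ball, such that
\[
\one_{\Omega_{0}} \sim \one_{\Omega_{1}} \sim \dots \sim \one_{\Omega_{N}}.
\]
For any \(k\), one may take \(\Omega_{0}\) arbitrarily close to a ball in the \(C^{k}\) sense.
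\end{corollary}

In the plane, this gives distinct Jordan domains with analytic boundaries, one of them convex, that have the same moments \(\iint z^{j} \dif x \dif y\) for all \(j \ge 0\).
Corollary~\ref{corollaryConvex} does not contradict \cite{GS}.
Together, the two results show that \(\Omega_{0}\) and \(\Omega_{i}\) must enclose a cavity in which their potentials differ.
We claim nothing about non-uniqueness under \eqref{eqUnion}.

One cannot take \(\Omega_{0} = D\) in Theorem~\ref{theoremMain}, as the case of a ball shows.
Nor is the analyticity of \(\Omega_{0}\) incidental.
This follows from a familiar application of free boundary regularity, which we recall in Section~\ref{sectionPerturbation}:

\begin{proposition}
\label{propositionNecessary}
Let \(\Omega\) be a smooth body.
If \eqref{eqFar} holds for some solid \(\Omega' \ne \Omega\), then \(\partial\Omega\) is analytic near one of its points.
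\end{proposition}

Bodies with nowhere analytic boundary are therefore determined by their potentials near infinity.
Thus, both the determined and the undetermined bodies are dense among smooth bodies.

The proof of Theorem~\ref{theoremMain} has three ingredients.
In Section~\ref{sectionPerturbation}, we show that a small change of density inside an analytic body can be traded for a small motion of its boundary.
In Section~\ref{sectionDensities}, we give a condition under which an analytic body \(\Omega\) is equivalent to a density with values in \([0, 1]\), carried by a body \(A\) that \emph{does not contain} \(\Omega\).
The condition fails for balls, but holds after a suitable small perturbation.
In Section~\ref{sectionCavity}, we replace this density by a body with a single cavity, which we open to the exterior through the part of \(\Omega\) that sticks out of \(A\).
The error made in opening the cavity lies inside \(\Omega\), and is absorbed by moving \(\partial\Omega\).

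Our construction modifies \(\Omega_{0}\) each time a new body is added, and so it does not answer the following

\begin{openproblem}
Does there exist a convex body \(\Omega\) such that \eqref{eqFar} holds for infinitely many smooth bodies \(\Omega'\)\,?
\end{openproblem}

\section{Perturbations of a body and proof of Proposition~\ref{propositionNecessary}}
\label{sectionPerturbation}

For a smooth body \(M\), we denote by \(d_{M}\) the signed distance to \(\partial M\), negative in \(M\).
We write \(\pi\) for the nearest point projection onto \(\partial M\) and \(\nu\) for the outward unit normal.
The \emph{normal graph} of a small function \(\psi\) on \(\partial M\) is the set of points \(x + \psi(x)\nu(x)\) with \(x \in \partial M\).
Approximating a defining function of \(M\) by polynomials, one finds functions \(\psi_{j} \to 0\) in \(C^{\infty}(\partial M)\) whose normal graphs are analytic.

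We rely on three classical facts.
In the first two, \(l \ge 1\) is an integer and \(0 < \gamma < 1\); see \cite{DLM}.
The third one is a special case of a theorem of Kinderlehrer and Nirenberg~\cite{KN}.

\begin{enumerate}[(i)]
\item Call a function \emph{piecewise} \(C^{l, \gamma}\) if it is \(C^{l, \gamma}\) up to the boundary on each side of \(\partial M\).
For every ball containing \(\overline{M}\), the map \(g \mapsto U^{g}\) is bounded from piecewise \(C^{l, \gamma}\) functions supported in that ball to piecewise \(C^{l + 2, \gamma}\) functions on that ball.

\item For \(\psi \in C^{l, \gamma}(\partial M)\), the single layer potential
\[
S\psi(x) \vcentcolon= \int_{\partial M} \Gamma(x - y) \psi(y) \dif\sigma(y)
\]
is continuous in \(\R^{n}\) and \(C^{1}\) up to the boundary on each side.
Its exterior and interior normal derivatives are \(-\psi/2 + K\psi\) and \(\psi/2 + K\psi\), where \(K\) is a compact operator on \(C^{l, \gamma}(\partial M)\).

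\item Let \(v\) be \(C^{2}\) up to the boundary on one side of a \(C^{1}\) hypersurface \(\Sigma\).
If \(\Delta v = 1\) on that side and \(v = \abs{\nabla v} = 0\) on \(\Sigma\), then \(\Sigma\) is analytic.
\end{enumerate}

We begin with the standard replacement of \(\one_{M}\) by a smooth density.

\begin{lemma}
\label{lemmaSmoothDensity}
Let \(M\) be a smooth body and let \(T\) be an open set, possibly empty, such that \(\partial M\) is analytic near each point of \(\partial M \setminus T\).
There exists \(m \in C_{c}^{\infty}(\R^{n})\), supported in \(\overline{M}\) and vanishing near \(\partial M \setminus T\), such that
\begin{equation}
\label{eqSmoothDensity}
U^{m} = U^{M} \quad \text{in \(\R^{n} \setminus \overline{M}\).}
\end{equation}
\end{lemma}

\begin{proof}
The Cauchy problem
\begin{equation}
\label{eqCauchy}
\Delta V = 1, \qquad V = \abs{\nabla V} = 0 \quad \text{on \(\partial M\)}
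\end{equation}
determines recursively all normal derivatives of \(V\) on \(\partial M\).
By Borel's lemma, there is a smooth function \(V_{1}\) with these derivatives, and then \(\Delta V_{1} - 1\) vanishes to infinite order on \(\partial M\).
Near \(\partial M \setminus T\), the Cauchy--Kovalevskaya theorem gives an exact solution \(V_{2}\), which has the same derivatives as \(V_{1}\) on \(\partial M\).
Let \(V \vcentcolon= V_{1} + \zeta(V_{2} - V_{1})\), where \(\zeta\) is a cut-off function supported in the domain of \(V_{2}\) and equal to \(1\) near \(\partial M \setminus T\).

Take another cut-off function \(\chi\), supported in a thin neighborhood of \(\partial M\) and equal to \(1\) near \(\partial M\).
The function
\begin{equation}
\label{eqDefinitionM}
m \vcentcolon= \bigl(1 - \Delta(\chi V)\bigr) \one_{M}
\end{equation}
is smooth in \(\R^{n}\) and vanishes near \(\partial M \setminus T\).
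Since \(\chi V\) has zero Cauchy data on \(\partial M\), Green's formula gives \eqref{eqSmoothDensity}.
\end{proof}

When \(M\) is analytic, we take \(T = \emptyset\) and let \(V\) be the exact solution of \eqref{eqCauchy}.
Since \(V = d_{M}^{2}/2 + O(\abs{d_{M}}^{3})\), we may assume that
\begin{equation}
\label{eqEstimateV}
V > 0 \quad \text{and} \quad \abs{\nabla V}^{2} \le C V
\quad \text{in \(M \cap \supp{\chi}\).}
\end{equation}
We denote the resulting density by \(m_{M} \in C_{c}^{\infty}(M)\).
We need the associated quadrature identity under a one-sided assumption:

\begin{lemma}
\label{lemmaQuadrature}
Let \(M\) be an analytic body.
If \(h\) is harmonic in \(M\) and \(h^{+} \in L^{1}(M)\), then \(h \in L^{1}(M)\) and
\[
\int_{M} h = \int_{M} h \, m_{M}.
\]
\end{lemma}

\begin{proof}
Take a smooth convex function \(\lambda\) such that \(\lambda(t) = 0\) for \(t \le 1\) and \(\lambda(t) = t - 2\) for \(t \ge 3\).
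For \(\eta > 0\), let \(V_{\eta} \vcentcolon= \eta \lambda(V/\eta)\).
By \eqref{eqEstimateV}, the functions
\[
\Delta V_{\eta} = \lambda'(V/\eta) + \lambda''(V/\eta) \frac{\abs{\nabla V}^{2}}{\eta}
\]
are nonnegative and uniformly bounded in \(M \cap \supp{\chi}\).
They converge pointwise to \(1\) there as \(\eta \to 0\).

Let \(M' = \{-t < d_{M} < 0\}\), with \(t\) so small that \(\chi = 1\) in \(M'\).
The restriction of \(\chi V_{\eta}\) to \(M\) has compact support, whence \(\int_{M} h \, \Delta(\chi V_{\eta}) = 0\).
For small \(\eta\), this reads
\[
\int_{M'} h \, \Delta V_{\eta}
= - \int_{M \setminus M'} h \, \bigl( \Delta(\chi V) - 2\eta \, \Delta\chi \bigr).
\]
The right-hand side is bounded, and so is \(\int_{M'} h^{+} \Delta V_{\eta}\).
By Fatou's lemma, \(h^{-} \in L^{1}(M')\).
Letting \(\eta \to 0\), we get \(\int_{M} h \, \Delta(\chi V) = 0\) by dominated convergence.
In view of \eqref{eqDefinitionM}, this is the conclusion.
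\end{proof}

Local solvability of the inverse problem goes back to Sretenskii, Ivanov and Prilepko; see \cite{Isakov}.
We include a proof of the version that we use.

\begin{proposition}
\label{propositionLocal}
Let \(M\) and \(m\) be as in Lemma~\ref{lemmaSmoothDensity}, let \(W\) be a bounded open neighborhood of \(\partial M\) and let \(k \ge 2\).
There exist \(\delta, C > 0\) with the following property.
For every bounded compactly supported \(f\) with \(\norm{U^{f}}_{C^{k + 4}(W)} < \delta\), there is a \(C^{k}\) diffeomorphism \(\Phi\) supported in \(W\) such that
\[
\norm{\Phi - \id}_{C^{k}} \le C \norm{U^{f}}_{C^{k + 4}(W)}.
\]
Moreover, if \(\supp{(m + f)} \subset \Phi(M)\), then \(\Phi\) is smooth, \(\Phi(M)\) is an analytic body and
\[
\one_{\Phi(M)} \sim \one_{M} + f.
\]
\end{proposition}

Before proving the proposition, we record a uniqueness property of exterior problems.
Let \(v\) be harmonic in a connected exterior domain with \(C^{2}\) boundary, of class \(C^{1}\) up to the boundary, and such that \(v = c\,\Gamma + o(1)\) at infinity for some \(c \in \R\).
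If at each boundary point the derivative of \(v\) vanishes in some transversal direction, then \(v = 0\).
Indeed, \(v\) tends to \(0\), \(+\infty\) or \(-\infty\) at infinity.
If it were not zero, it would be nonconstant and would attain a global extremum on the boundary, in contradiction with Hopf's lemma.

\begin{proof}[Proof of Proposition~\ref{propositionLocal}]
Fix \(0 < \gamma < 1\) and a cut-off function \(\zeta\), equal to \(1\) near \(\partial M\) and supported in a thin tubular neighborhood contained in \(W\).
For small \(\psi \in X \vcentcolon= C^{k, \gamma}(\partial M)\), let
\[
\Phi_{\psi} \vcentcolon= \id + \zeta \, (\psi\nu) \circ \pi,
\qquad
M_{\psi} \vcentcolon= \Phi_{\psi}(M),
\qquad
w_{\psi} \vcentcolon= (\nabla U^{M_{\psi}}) \circ \Phi_{\psi}.
\]
Fix also a ball \(B\) that contains \(\overline{M} \cup \overline{W}\).

\begin{Claim}
The map \(\psi \mapsto w_{\psi}\) is smooth from a neighborhood of \(0\) in \(X\) to the piecewise \(C^{k, \gamma}\) vector fields on \(B\).
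\end{Claim}

\begin{proof}[Proof of the Claim]
For a constant vector \(e\), the function \(e \cdot \nabla U^{M_{\psi}}\) has a square integrable gradient and vanishes at infinity.
Its Laplacian is \(-\Div{(\one_{M_{\psi}} e)}\).
Let
\[
J_{\psi} \vcentcolon= (\det D\Phi_{\psi}) (D\Phi_{\psi})^{-1}
\quad \text{and} \quad
Q_{\psi} \vcentcolon= J_{\psi} (D\Phi_{\psi})^{-T} - I.
\]
By a change of variables, \(v \vcentcolon= e \cdot w_{\psi}\) satisfies \(-\Delta v = \Div{F}\), where \(F \vcentcolon= Q_{\psi} \nabla v + \one_{M} J_{\psi} e\) belongs to \(L^{2}\) and is supported in \(B\).
Hence, \(v = \Div{U^{F}}\) and
\begin{equation}
\label{eqNeumannSeries}
F = Q_{\psi} \nabla \Div{U^{F}} + \one_{M} J_{\psi} e.
\end{equation}
The matrices \(J_{\psi}\) and \(Q_{\psi}\) depend smoothly on \(\psi\) in \(C^{k - 1, \gamma}\).
Moreover, \(Q_{0} = 0\) and \(Q_{\psi}\) is supported in \(\supp{\zeta}\).
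For small \(\psi\), the operator \(F \mapsto Q_{\psi} \nabla \Div{U^{F}}\) is therefore a contraction in \(L^{2}(B)\), by Plancherel's theorem.
By (i), it is also a contraction in the space of piecewise \(C^{k - 1, \gamma}\) fields supported in \(\overline{B}\).
The unique \(L^{2}\) solution of \eqref{eqNeumannSeries} thus belongs to the latter space, where it depends smoothly on \(\psi\).
Another application of (i) proves the claim.
\end{proof}

For small \(\psi \in X\) and \(u \in C^{k + 4}(W)\), define
\[
\Psi(\psi, u) \vcentcolon= \nu \cdot \bigl( w_{\psi} - (\nabla U^{m} + \nabla u) \circ \Phi_{\psi} \bigr)
\quad \text{on \(\partial M\).}
\]
By the Claim, \(\Psi\) is a \(C^{1}\) map with values in \(X\).
By \eqref{eqSmoothDensity}, \(\Psi(0, 0) = 0\).
At every point outside \(\overline{M}\),
\[
\frac{\mathrm{d}}{\mathrm{d}t}\Big|_{t = 0} \bigl( w_{t\psi} - (\nabla U^{m}) \circ \Phi_{t\psi} \bigr)
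= \nabla S\psi + \zeta \, (D^{2}U^{M} - D^{2}U^{m}) \, (\psi\nu) \circ \pi
= \nabla S\psi.
\]
Since this derivative exists in the piecewise \(C^{k, \gamma}\) norm, we may take its trace from the exterior.
By (ii),
\[
D_{\psi}\Psi(0, 0) = - \frac{1}{2} I + K.
\]
If \(\psi\) lies in the kernel of this operator, then \(S\psi = 0\) outside \(M\) by the uniqueness property above.
The maximum principle gives \(S\psi = 0\) in \(M\), and then \(\psi = 0\) by (ii).
By the Fredholm alternative, \(D_{\psi}\Psi(0, 0)\) is an isomorphism of \(X\).

The Implicit Function Theorem now provides, for small \(u = U^{f}|_{W}\), a solution \(\psi\) of \(\Psi(\psi, u) = 0\) with \(\norm{\psi}_{X} \le C \norm{u}_{C^{k + 4}(W)}\).
We take \(\Phi \vcentcolon= \Phi_{\psi}\).

Assume that \(\supp{(m + f)} \subset M_{\psi}\).
The function \(v \vcentcolon= U^{m + f} - U^{M_{\psi}}\) is of class \(C^{1}\) in \(\R^{n}\) and harmonic outside \(\overline{M_{\psi}}\).
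For each \(x \in \partial M\), its derivative at \(\Phi_{\psi}(x)\) vanishes in the transversal direction \(\nu(x)\).
Therefore, \(v = 0\) outside \(M_{\psi}\), which gives \(\one_{M_{\psi}} \sim \one_{M} + f\).
On the inner side of \(\partial M_{\psi}\), we have \(\Delta v = 1\), and \(v\) is \(C^{2}\) up to the boundary by the Claim.
By (iii), \(\partial M_{\psi}\) is analytic.
In particular, \(\psi\) and \(\Phi\) are smooth.
\end{proof}

We apply Proposition~\ref{propositionLocal} in two ways.

\begin{corollary}
\label{corollaryAbsorption}
Let \(M\) be an analytic body, \(E \subset M\) a compact set, \(W\) an open neighborhood of \(\partial M\) and \(k \ge 2\).
Let \((f_{j})\) be a uniformly bounded sequence of functions supported in \(E\) that converges weakly to \(0\) in \(L^{2}\).
For large \(j\), there are diffeomorphisms \(\Phi_{j}\) supported in \(W\) such that \(\Phi_{j} \to \id\) in \(C^{k}\), each \(\Phi_{j}(M)\) is an analytic body and
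\[
\one_{\Phi_{j}(M)} \sim \one_{M} + f_{j}.
\]
\end{corollary}

\begin{proof}
We may assume that \(\overline{W}\) is compact and disjoint from \(E \cup \supp{m_{M}}\).
Then, \(U^{f_{j}} \to 0\) in \(C^{k + 4}(W)\).
Every diffeomorphism \(\Phi\) supported in \(W\) fixes \(E \cup \supp{m_{M}}\), so this set lies in \(\Phi(M)\).
Proposition~\ref{propositionLocal} thus applies.
\end{proof}

In particular, given \(\epsilon > 0\), there is \(\kappa > 0\) such that every \(f\) with \(\abs{f} \le 2\), \(\supp{f} \subset E\) and \(\abs{\supp{f}} \le \kappa\) admits such a diffeomorphism \(\Phi\) with \(\norm{\Phi - \id}_{C^{k}} < \epsilon\).
We then say that \(M\) \emph{absorbs} \(f\) by means of \(\Phi\).

\begin{corollary}
\label{corollaryAnalytic}
Let \(M\) and \(T\) be as in Lemma~\ref{lemmaSmoothDensity} and let \(W\) be an open neighborhood of \(\partial M\).
There exist \(f \in C_{c}^{\infty}(T)\) with \(\abs{f} \le 1\) and a diffeomorphism \(\Phi\) supported in \(W\) such that \(\Phi(M)\) is an analytic body and \(\one_{\Phi(M)} \sim \one_{M} + f\).
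\end{corollary}

\begin{proof}
We may assume that \(W\) is bounded.
Take \(\beta \in C_{c}^{\infty}(-2, 2)\) with \(\beta = 1\) in \([-1, 1]\) and let
\[
f_{\eta} \vcentcolon= - \beta(d_{M}/\eta) \, m.
\]
Since \(m\) vanishes near \(\partial M \setminus T\), we have \(f_{\eta} \in C_{c}^{\infty}(T)\) for small \(\eta\).
Since \(m\) vanishes to infinite order on \(\partial M\), each derivative of \(f_{\eta}\) is \(O(\eta^{2})\).
For small \(\eta\), the diffeomorphism given by Proposition~\ref{propositionLocal} with \(k = 2\) then satisfies \(\abs{\Phi - \id} < \eta\).
Hence,
\[
\supp{(m + f_{\eta})} \subset \{d_{M} \le -\eta\} \subset \Phi(M),
\]
and the conclusion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propositionNecessary}]
The function \(v \vcentcolon= U^{\Omega'} - U^{\Omega}\) vanishes in the unbounded component \(E\) of \(\R^{n} \setminus (\overline{\Omega} \cup \overline{\Omega'})\).
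Suppose that \(\partial E \subset \overline{\Omega'}\).
By connectedness, \(E = \R^{n} \setminus \overline{\Omega'}\), and so \(\Omega \subset \Omega'\).
The two solids have the same volume by \eqref{eqFar}, whence \(\Omega = \Omega'\), which is excluded.

There is thus a point \(x \in \partial E \setminus \overline{\Omega'}\), necessarily on \(\partial\Omega\).
Near \(x\), the function \(v\) vanishes outside \(\Omega\) and satisfies \(\Delta v = 1\) in \(\Omega\).
As \(v \in C^{1}(\R^{n})\), we conclude using (i) and (iii).
\end{proof}

\section{Nodal bodies and bounded densities}
\label{sectionDensities}

Given smooth bodies \(\Omega \subset A\), whose boundaries may touch, we say that \(\Omega\) is \emph{nodal} in \(A\) if there is a harmonic function \(h \not\equiv 0\) in \(A\) such that
\[
h \le 0 \quad \text{in \(\Omega\)}
\qquad \text{and} \qquad
h \ge 0 \quad \text{in \(A \setminus \overline{\Omega}\).}
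\]

\begin{example}
If \(\Omega\) is the unit ball and \(a \in \partial\Omega \cap \partial A\), then \(\Omega\) is nodal in \(A\), as one sees with \(h(x) = (\abs{x}^{2} - 1)/\abs{x - a}^{n}\).
This is the function behind Kuran's characterization of balls~\cite{Kuran}.
\end{example}

We show that, in the absence of such a function, the mass of \(\Omega\) can be rearranged inside every small translate of \(A\).
The duality in the proof is the one from Markov's moment problem; see \cite{KreinNudelman}.

\begin{proposition}
\label{propositionDensity}
Let \(\Omega \subset A\) be analytic bodies such that \(\Omega\) is not nodal in \(A\).
Given a compact set \(L \subset \Omega\), let
\[
Z_{\delta} \vcentcolon= \bigl\{ x \in A \setminus L : \dist(x, \partial A) > \delta \bigr\}.
\]
For every sufficiently small \(\delta > 0\) and \(v \in \R^{n}\), there exists a measurable function \(0 \le \theta \le \one_{Z_{\delta}}\) such that
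\[
\one_{A + v} - \theta \sim \one_{\Omega}.
\]
\end{proposition}

\begin{proof}
Let \(\mu_{v} \vcentcolon= m_{A}(\cdot - v) - m_{\Omega}\), so that \(\mu_{v} \sim \one_{A + v} - \one_{\Omega}\).
Take a compact set \(E \subset A\) that contains \(L\) and a neighborhood of \(\supp{m_{A}} \cup \supp{m_{\Omega}}\).
We claim that there is \(c > 0\) such that
\begin{equation}
\label{eqDuality}
\int h \, \mu_{0} + c \max_{E}{\abs{h}} \le \int_{Z_{c}} h^{+}
\quad \text{for every harmonic polynomial \(h\).}
\end{equation}

Otherwise, there are harmonic polynomials \(h_{j}\) with
\[
\max_{E}{\abs{h_{j}}} = 1
\quad \text{and} \quad
\int_{Z_{1/j}} h_{j}^{+} < \int h_{j} \, \mu_{0} + \frac{1}{j}.
\]
The right-hand side is bounded and \(\abs{h_{j}} \le 1\) in \(L\).
Thus, \((h_{j}^{+})\) is bounded in \(L^{1}\) on compact subsets of \(A\).
By the mean value property, \((h_{j})\) is locally bounded from above.
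By Harnack's inequality, a subsequence converges locally uniformly in \(A\) to a harmonic function \(h\) with \(\max_{E}{\abs{h}} = 1\).
Fatou's lemma gives
\[
\int_{A \setminus L} h^{+} \le \int h \, \mu_{0}.
\]
In particular, \(h^{+} \in L^{1}(A)\).
By Lemma~\ref{lemmaQuadrature}, applied to \(A\) and to \(\Omega\), the right-hand side equals \(\int_{A \setminus \Omega} h\).
Therefore,
\[
\int_{\Omega \setminus L} h^{+} + \int_{A \setminus \Omega} h^{-} \le 0.
\]
It follows that \(h \ge 0\) in \(A \setminus \overline{\Omega}\) and \(h \le 0\) in \(\Omega \setminus L\).
By the maximum principle, \(h \le 0\) in \(\Omega\).
Hence, \(\Omega\) is nodal in \(A\), and this contradiction proves \eqref{eqDuality}.

For small \(v\), the function \(\mu_{v} - \mu_{0}\) is supported in \(E\) and its \(L^{1}\) norm is at most \(c\).
For \(\delta \le c\), we deduce from \eqref{eqDuality} that
\[
\int h \, \mu_{v} \le \int_{Z_{\delta}} h^{+}
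\quad \text{for every harmonic polynomial \(h\).}
\]
By the Hahn--Banach theorem, the left-hand side extends to a linear functional on \(L^{1}(Z_{\delta})\) that is dominated by \(g \mapsto \int_{Z_{\delta}} g^{+}\).
Such a functional is represented by a function \(\theta\) with values in \([0, 1]\).
Extending \(\theta\) by zero, we get \(\theta \sim \mu_{v}\).
\end{proof}

To find bodies that are not nodal, it is enough to approximate a body that is not analytic:

\begin{lemma}
\label{lemmaNodal}
Let \(D\) and \(B\) be smooth bodies and let \(v_{j} \to v\) in \(\R^{n}\).
Let \(D_{j} \subset B + v_{j}\) be smooth bodies bounded by the normal graphs of functions that converge to \(0\) in \(C^{2}(\partial D)\).
If each \(D_{j}\) is nodal in \(B + v_{j}\), then \(\partial D\) is analytic near every point of \(\partial D \cap (B + v)\).
\end{lemma}

\begin{proof}
Fix \(a \in D\).
For large \(j\), there is a harmonic function \(g_{j}\) in \(B + v_{j}\) that is positive in \(D_{j}\), nonpositive outside \(\overline{D_{j}}\), and satisfies \(g_{j}(a) = 1\).
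We first check that
\begin{equation}
\label{eqL1}
\int_{D_{j}} g_{j} \le C.
\end{equation}
Denote by \(G_{j}\) the Green function of \(D_{j}\) and let \(u_{j} \vcentcolon= \int_{D_{j}} G_{j}(\cdot, y) \dif y\).
The bodies \(D_{j}\) satisfy uniform exterior and interior ball conditions.
The usual barriers and Harnack's inequality then give
\[
u_{j} \le C' \dist(\cdot, \partial D_{j}) \le C \, G_{j}(a, \cdot) \quad \text{in \(D_{j}\),}
\]
with constants independent of \(j\).
For \(t > 0\), the function \(\min{\{g_{j}, t u_{j}\}}\) is the Green potential of a nonnegative measure \(\mu\).
Hence,
\[
\int_{D_{j}} \min{\{g_{j}, t u_{j}\}}
= \int u_{j} \dif\mu
\le C \int G_{j}(a, \cdot) \dif\mu
\le C g_{j}(a),
\]
and \eqref{eqL1} follows as \(t \to \infty\).

By \eqref{eqL1}, the functions \(g_{j}^{+}\) are bounded in \(L^{1}\).
As in the previous proof, a subsequence of \((g_{j})\) converges locally uniformly in \(B + v\), which contains \(D\), to a harmonic function \(g\) with \(g(a) = 1\).
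This function is positive in \(D\) and nonpositive outside \(\overline{D}\).
It thus vanishes on \(\partial D \cap (B + v)\), where \(\nabla g \ne 0\) by Hopf's lemma.
Near each point of this set, \(\partial D\) coincides with the analytic hypersurface \(\{g = 0\}\).
\end{proof}

\section{From a bounded density to an analytic body}
\label{sectionCavity}

Throughout this section, we are given
\begin{itemize}
\item an analytic body \(A\),
\item a connected open set \(Z\) with \(\overline{Z} \subset A\),
\item a measurable function \(0 \le \theta \le \one_{Z}\),
\item a bounded connected open set \(T\) that meets both \(Z\) and \(\R^{n} \setminus \overline{A}\).
\end{itemize}
We prove that \(\one_{A} - \theta\) is equivalent to an analytic body, up to an error located in \(T\):

\begin{proposition}
\label{propositionCavity}
For every open neighborhood \(W\) of \(\partial A\), there exist a diffeomorphism \(G\) supported in \(Z \cup T \cup W\) and a function \(f\) with compact support in \(T\) such that \(\abs{f} \le 2\), \(G(A)\) is an analytic body and
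\[
\one_{G(A)} \sim \one_{A} - \theta + f.
\]
\end{proposition}

We first draw the exterior of \(A\) into \(Z\) through \(T\).

\begin{lemma}
\label{lemmaCavity}
There exist diffeomorphisms \(G_{j}\) supported in \(Z \cup T\) such that
\[
\one_{Z \setminus G_{j}(A)} \rightharpoonup \theta \quad \text{weakly in \(L^{2}\)}
\]
and \(\partial G_{j}(A)\) is analytic near each of its points outside \(T\).
\end{lemma}

\begin{proof}
By Vitali's covering theorem, applied in each cube of a fine grid, \(\theta\) is the weak limit of a sequence \((\one_{P_{j}})\), where \(P_{j}\) is a finite union of disjoint closed balls in \(Z\).
By the same theorem, there is a finite union \(Q_{j}\) of disjoint closed balls in \(Z \setminus P_{j}\) such that \(\abs{Z \setminus (P_{j} \cup Q_{j})} < 1/j\).

The set \(Z \cup T\) is connected and \(n \ge 2\).
Hence, the diffeomorphisms supported in \(Z \cup T\) act transitively on ordered tuples of distinct points of this set.
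Choose one that fixes the centers of the balls of \(Q_{j}\) and maps some points of \(T \setminus \overline{A}\) to the centers of the balls of \(P_{j}\).
The image of \(A\) contains a neighborhood of the former centers and misses a neighborhood of the latter ones.
We now compose with radial expansions about all centers, supported in slightly larger disjoint balls in \(Z\).
This yields a diffeomorphism \(G_{j}\) supported in \(Z \cup T\) with
\[
Q_{j} \subset G_{j}(A) \quad \text{and} \quad P_{j} \cap G_{j}(A) = \emptyset,
\]
and the weak convergence follows.

It remains to achieve the analyticity.
Let \(\Sigma \vcentcolon= G_{j}(\partial A)\).
The set \(\Sigma \setminus T\) is the disjoint union of \(\partial A \setminus T\), near which \(\Sigma\) coincides with \(\partial A\), and a compact set \(\Sigma' \subset Z\).
Take \(\zeta \in C_{c}^{\infty}(\Sigma \cap Z)\) equal to \(1\) near \(\Sigma'\), and a function \(\psi \in C^{\infty}(\Sigma)\) whose normal graph is analytic.
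If \(\psi\) is small enough in \(C^{1}\), the normal graph of \(\zeta\psi\) is analytic near each of its points outside \(T\).
It is the image of \(\Sigma\) under a diffeomorphism supported in \(Z\), which changes \(G_{j}(A)\) by a set of measure less than \(1/j\).
It suffices to compose \(G_{j}\) with this diffeomorphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propositionCavity}]
We may assume that \(W \cap \overline{Z} = \emptyset\).
Take a connected open set \(T'\) with \(\overline{T'} \subset T\) that still meets \(Z\) and \(\R^{n} \setminus \overline{A}\).
Let \(G_{j}\) be given by Lemma~\ref{lemmaCavity} with \(T'\) in place of \(T\).
We can write
\[
\one_{G_{j}(A)} = \one_{A} - p_{j} + q_{j},
\]
where \(p_{j} \vcentcolon= \one_{Z \setminus G_{j}(A)}\) and \(\abs{q_{j}} \le \one_{T'}\).

By Corollary~\ref{corollaryAbsorption}, for large \(j\) there is a diffeomorphism \(\Phi\) supported in \(W\) such that \(\Phi(\overline{T'}) \subset T\), \(\Phi(A)\) is an analytic body and
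\[
\one_{\Phi(A)} \sim \one_{A} + p_{j} - \theta.
\]
Let \(M \vcentcolon= \Phi(G_{j}(A))\).
Since \(\Phi\) is the identity in \(Z\),
\[
\one_{M}
= \one_{\Phi(A)} - p_{j} + q_{j} \circ \Phi^{-1}
\sim \one_{A} - \theta + q_{j} \circ \Phi^{-1}.
\]
The last term is bounded by \(1\) and has compact support in \(T\).

Consider a point of \(\partial M \setminus T\).
If it lies in \(Z\), then \(\partial M\) coincides near it with \(\partial G_{j}(A)\).
Otherwise, it lies in \(\Phi(\partial A \setminus T')\), and \(\partial M\) coincides near it with \(\partial\Phi(A)\).
In both cases, \(\partial M\) is analytic near that point.
Since \(\partial M \subset Z \cup T \cup W\), we conclude by applying Corollary~\ref{corollaryAnalytic} to \(M\) with this neighborhood.
\end{proof}

\section{Proof of Theorem~\ref{theoremMain}}
\label{sectionProof}

We may assume that \(k \ge 2\) and that \(\partial D\) fails to be analytic near some point \(z\).
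Indeed, if \(\partial D\) is analytic, we replace it by the normal graph of a small nonzero smooth function that vanishes on a nonempty open subset of \(\partial D\), and we decrease \(\epsilon\).

In this section, \(d = d_{D}\), \(\pi\) and \(\nu\) refer to \(D\).
We may also assume that \(\{\abs{d} < 2\epsilon\}\) is a tubular neighborhood of \(\partial D\).
Let
\[
\mathcal{O} \vcentcolon= \{\abs{d} < \epsilon\}
\quad \text{and} \quad
L \vcentcolon= \{d \le -3\epsilon/4\}.
\]
We call a body \emph{admissible} if it is analytic and is the image of \(D\) under a diffeomorphism supported in \(\mathcal{O}\).
The set \(\{d > \epsilon\}\) is connected and disjoint from all admissible bodies.
By unique continuation, property (c) thus reduces to \(\one_{\Omega_{0}} \sim \dots \sim \one_{\Omega_{N}}\).

We first construct \(N\) bodies that contain \(\overline{D}\) and almost touch it, each at a different place.
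Take distinct points \(x_{1}, \dots, x_{N} \in \partial D \setminus \{z\}\), and \(r > 0\) so small that the sets
\[
O_{i} \vcentcolon= \bigl\{ x \in \mathcal{O} : \abs{\pi(x) - x_{i}} < r \bigr\}
\]
are pairwise disjoint and do not contain \(z\).
Fix \(0 < \eta < \min{\{r/14, \epsilon/10\}}\).
By approximation, there are analytic bodies \(B_{i}\) bounded by the normal graphs of smooth functions \(b_{i}\) on \(\partial D\) such that
\[
0 < b_{i} < 4\eta,
\qquad
b_{i}(x_{i}) < \eta,
\qquad
b_{i}(x) > 3\eta \quad \text{if \(\abs{x - x_{i}} \ge r/2\).}
\]

For \(\abs{v} \le 2\eta\), the boundary of \(B_{i} + v\) lies in \(\{-2\eta < d < 6\eta\}\).
Cutting off the constant vector field \(v\), one sees that \(B_{i} + v\) is admissible.
Moreover,
\begin{equation}
\label{eqContainment}
\{d \le \eta\} \setminus O_{i} \subset B_{i} + v
\quad \text{for \(\abs{v} \le 2\eta\).}
\end{equation}
To see this, let \(x\) belong to the left-hand side and let \(x' = x - v\).
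If \(d(x') \le 0\), then \(x' \in B_{i}\).
Otherwise, \(0 < d(x') \le 3\eta\) and \(\abs{d(x)} \le 2\eta\), whence \(\abs{\pi(x') - \pi(x)} \le 7\eta < r/2\).
Thus, \(b_{i}(\pi(x')) > 3\eta \ge d(x')\), and again \(x' \in B_{i}\).

The results of Section~\ref{sectionDensities} now give the following

\begin{lemma}
\label{lemmaSetup}
There exists an admissible body \(\Omega\), the image of \(D\) under a diffeomorphism supported in \(\mathcal{O}\) and arbitrarily close to the identity in \(C^{k}\), with the following property.
For each \(i \in \{1, \dots, N\}\), there are an admissible body \(A_{i}\), a connected open set \(Z_{i} \subset \mathcal{O}\) with \(\overline{Z_{i}} \subset A_{i}\), a function \(0 \le \theta_{i} \le \one_{Z_{i}}\) and a closed segment \(S_{i} \subset \Omega \cap O_{i}\) such that
\begin{enumerate}[(1)]
\item \(\one_{A_{i}} - \theta_{i} \sim \one_{\Omega}\),
\item \(S_{i}\) joins a point \(y_{i} \notin \overline{A_{i}}\) to a point of \(Z_{i}\),
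\item \(\Omega \cap O_{j} \subset A_{i}\) and \(S_{j} \cap Z_{i} = \emptyset\) for every \(j \ne i\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(D_{l}\) be analytic bodies bounded by the normal graphs of functions that converge to \(0\) in \(C^{k}(\partial D)\).
For large \(l\) and every \(i\),
\[
\{d \le -\eta/2\} \subset D_{l}
\quad \text{and} \quad
\overline{D_{l}} \subset B_{i} \cap \{d < \eta\}.
\]
Let \(\tau_{i, l}\) be the smallest \(\tau > 0\) such that \(\overline{D_{l}} \not\subset B_{i} - \tau\nu(x_{i})\).
Since \(x_{i} - \frac{\eta}{2}\nu(x_{i}) \in D_{l}\) and \(x_{i} + \eta\nu(x_{i}) \notin B_{i}\), we have \(\tau_{i, l} \le 3\eta/2\).
The body \(B_{i} - \tau_{i, l}\,\nu(x_{i})\) contains \(D_{l}\), and their boundaries touch.

For each \(i\), the body \(D_{l}\) is nodal in \(B_{i} - \tau_{i, l}\,\nu(x_{i})\) for at most finitely many \(l\).
Otherwise, we could apply Lemma~\ref{lemmaNodal} along a subsequence for which \(\tau_{i, l}\) converges.
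By \eqref{eqContainment}, the limiting translate of \(B_{i}\) contains \(z\), and so \(\partial D\) would be analytic near \(z\).

We may thus fix an arbitrarily large \(l\) such that \(\Omega \vcentcolon= D_{l}\) is nodal in none of the bodies \(A_{i}' \vcentcolon= B_{i} - \tau_{i, l}\,\nu(x_{i})\).
Let \(a_{i} \in \partial\Omega \cap \partial A_{i}'\) and let \(e_{i}\) be the outward unit normal of \(A_{i}'\) at \(a_{i}\).
For \(0 < t < \delta < \eta/2\), set
\[
A_{i} \vcentcolon= A_{i}' - t e_{i}
\quad \text{and} \quad
Z_{i}' \vcentcolon= \bigl\{ x \in A_{i}' \setminus L : \dist(x, \partial A_{i}') > \delta \bigr\}.
\]
Then, \(Z_{i}' \subset \mathcal{O}\) and \(\overline{Z_{i}'} \subset A_{i}\).
For small \(\delta\), the set \(Z_{i}'\) is the region between two nested connected hypersurfaces, so it is connected.
For small \(\delta\), Proposition~\ref{propositionDensity} also gives \(0 \le \theta_{i} \le \one_{Z_{i}'}\) satisfying (1).

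The body \(A_{i}\) is a translate of \(B_{i}\) by a vector of length less than \(2\eta\).
It is therefore admissible, and it contains \(\Omega \setminus O_{i}\) by \eqref{eqContainment}.
For small \(t\), we have \(a_{i} \notin \overline{A_{i}}\).
We can then choose \(y_{i} \in \Omega \setminus \overline{A_{i}}\), which necessarily satisfies \(y_{i} \in O_{i}\) and \(d(y_{i}) > -2\eta\).
Let \(S_{i}\) be the segment, normal to \(\partial D\), that joins \(y_{i}\) to \(\{d = -\epsilon/2\}\).
Since \(\partial\Omega\) is a normal graph, \(S_{i} \subset \Omega \cap O_{i}\).
Its second endpoint belongs to \(Z_{i}'\), because \(\epsilon/2 - 2\eta > \delta\).

Finally, let \(j \ne i\).
By \eqref{eqContainment} and the bound \(\tau_{i, l} \le 3\eta/2\), the segment \(S_{j}\) lies in \(A_{i}'\), at distance at least \(\eta/2\) from its boundary.
Hence, \(S_{j} \subset Z_{i}'\).
A connected open set remains connected after the removal of finitely many disjoint closed segments contained in it.
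We may thus take
\[
Z_{i} \vcentcolon= Z_{i}' \setminus \bigcup_{j \ne i} S_{j}
\]
and modify \(\theta_{i}\) on a null set.
\end{proof}

Take compact neighborhoods \(F_{i} \subset \Omega \cap O_{i}\) of the segments \(S_{i}\).
By Corollary~\ref{corollaryAbsorption}, there is \(\kappa > 0\) such that, whenever
\begin{equation}
\label{eqErrors}
\abs{f_{j}} \le 2,
\qquad
\supp{f_{j}} \subset F_{j},
\qquad
\abs{\supp{f_{j}}} \le \kappa,
\end{equation}
the following holds:
\begin{itemize}
\item \(\Omega\) absorbs \(f_{1} + \dots + f_{N}\) by means of a diffeomorphism supported in \(\mathcal{O} \setminus \bigcup_{j} F_{j}\), within any prescribed \(C^{k}\) distance from the identity;
\item \(A_{i}\) absorbs \(f_{1} + \dots + f_{i - 1}\) by means of a diffeomorphism supported in \(\mathcal{O}\) that fixes \(y_{i}\) and every point of \(\overline{Z_{i}} \cup \bigcup_{j \ne i} F_{j}\).
\end{itemize}
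We now construct the bodies one at a time.

\begin{Claim}
For each \(i \in \{0, \dots, N\}\), there are functions \(f_{1}, \dots, f_{i}\) satisfying \eqref{eqErrors} and admissible bodies \(M_{1}, \dots, M_{i}\) such that, for \(1 \le l \le i\),
\begin{equation}
\label{eqInduction}
\one_{M_{l}} \sim \one_{\Omega} + f_{1} + \dots + f_{i},
\qquad
y_{l} \notin \overline{M_{l}},
\qquad
S_{j} \subset M_{l} \quad \text{for all \(j \in \{1, \dots, N\} \setminus \{l\}\).}
\end{equation}
\end{Claim}

\begin{proof}[Proof of the Claim]
There is nothing to prove for \(i = 0\).
Assume that the statement holds for \(i - 1\), and let \(g \vcentcolon= f_{1} + \dots + f_{i - 1}\).
Since \(A_{i}\) absorbs \(g\), there is an admissible body \(A\) with
\[
\one_{A} - \theta_{i} \sim \one_{\Omega} + g,
\qquad
y_{i} \notin \overline{A},
\qquad
\overline{Z_{i}} \cup \bigcup_{j \ne i} S_{j} \subset A.
\]

The segment \(S_{i}\) lies in each of the bodies \(M_{1}, \dots, M_{i - 1}\).
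Let \(T\) be its open \(\rho\)-neighborhood with the point \(y_{i}\) removed.
This set is connected, and it meets \(Z_{i}\) and \(\R^{n} \setminus \overline{A}\).
For small \(\rho\), we have \(T \subset F_{i}\) and \(\abs{T} \le \kappa\).
By Corollary~\ref{corollaryAbsorption}, for small \(\rho\) each \(M_{l}\) with \(l < i\) also absorbs every function \(f\) with \(\abs{f} \le 2\) and \(\supp{f} \subset T\).
It does so by means of a diffeomorphism supported in \(\mathcal{O}\) that fixes \(y_{l}\) and the segments \(S_{j}\) with \(j \ne l\).

Take an open neighborhood \(W \subset \mathcal{O}\) of \(\partial A\) that misses \(y_{i}\) and the segments \(S_{j}\) with \(j \ne i\).
We apply Proposition~\ref{propositionCavity} to \(A\), \(Z_{i}\), \(\theta_{i}\), \(T\) and \(W\).
It gives an admissible body \(M_{i} = G(A)\) and a function \(f_{i}\) supported in \(T\), with \(\abs{f_{i}} \le 2\), such that
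\[
\one_{M_{i}} \sim \one_{A} - \theta_{i} + f_{i} \sim \one_{\Omega} + g + f_{i}.
\]
The point \(y_{i}\) and the segments \(S_{j}\) with \(j \ne i\) lie outside \(Z_{i} \cup T \cup W\), so they are fixed by \(G\).
Hence, \(M_{i}\) satisfies \eqref{eqInduction}.
It remains to replace each \(M_{l}\) with \(l < i\) by the body obtained from it by absorbing \(f_{i}\).
\end{proof}

We apply the Claim with \(i = N\) and take \(\Omega_{l} \vcentcolon= M_{l}\) for \(1 \le l \le N\).
Let \(\Omega_{0}\) be the body obtained from \(\Omega\) by absorbing \(f_{1} + \dots + f_{N}\).
All these bodies are admissible and
\[
\one_{\Omega_{l}} \sim \one_{\Omega} + f_{1} + \dots + f_{N}
\quad \text{for \(0 \le l \le N\),}
\]
which gives (c).
For \(1 \le i \le N\), the point \(y_{i}\) belongs to \(\Omega_{l}\) if and only if \(l \ne i\).
The bodies are thus pairwise distinct, which is (a).
Finally, \(\Omega_{0}\) is the image of \(D\) under the composition of two diffeomorphisms that may be taken arbitrarily close to the identity in \(C^{k}\), and (b) follows.
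\qed

\end{document}
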